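\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\pr}{\mathrm{pr}}

\title{ON $J$-HOLOMORPHIC CURVES NEAR A SINGULAR POINT AND THE WEINSTEIN CONJECTURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strong Weinstein conjecture for the link of every isolated complex singularity, in every dimension. More generally, we show that every compact subset of the symplectization of such a link has finite Hofer--Zehnder capacity, so that the almost existence theorem for periodic orbits holds there. The singularity need not be $\Q$-Gorenstein, smoothable or quasi-homogeneous. The analytic input is a compactness theorem: holomorphic curves that avoid the singular point run into it only in real codimension two.
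\end{abstract}

\tableofcontents

\section{Introduction}

In 1979 Weinstein \cite{We} asked whether Reeb flows on closed manifolds must have closed orbits. In 1993 Hofer \cite{Ho} showed how to find such orbits at the punctures of Gromov's $J$-holomorphic curves, and this led to the compactness theory for manifolds with cylindrical ends \cite{BEHWZ}. Bao \cite{Bao} extended that theory to asymptotically cylindrical ends of Morse--Bott type. A basic example in \cite{Bao} is the punctured neighborhood of a smooth point, which is a negative end over the standard contact sphere. A punctured neighborhood of an isolated \emph{singular} point is also a negative end, now over the link of the singularity. However, its complex structure comes with no cylindrical model, and the Reeb dynamics of the link is not known in advance. In this paper we develop a compactness theory for these ends and use it to prove the Weinstein conjecture for all links. We obtain the strong form of \cite{ACH}, which asks for a null-homologous collection of closed orbits, and we obtain almost existence for arbitrary Hamiltonians on the symplectization.

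For surface singularities the existence of a closed orbit is a case of Taubes' theorem \cite{Ta}. In higher dimensions the closest earlier result is McLean's formula for the minimal discrepancy \cite{McL2}. It produces a closed orbit for every contact form on the link $M$, provided that the singularity is normal and numerically $\Q$-Gorenstein and that $H^1(M;\Q)=0$. These hypotheses give a grading, and the curves in \cite{McL2} are controlled by their indices. We make no such hypothesis and use no grading.

There are two difficulties. First, a link need not have an exact filling, and a curve which approaches the singular point develops bubbles whose Chern numbers are not under control. We deal with this by a convergent version of the theorem of Grinberg--Kazhdan \cite{GK} and Drinfeld \cite{Dr} on arc spaces. Second, a link has only local circle symmetries, one near each exceptional divisor of a resolution. Each of them yields an estimate on its own region, and we add these estimates by a Poisson commuting partition of unity, in the manner of Entov and Polterovich \cite{EP}.

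Several other ideas are borrowed. Counting Floer curves with one prescribed intersection with a divisor is the idea behind the log PSS maps of Ganatra and Pomerleano \cite{GP1,GP2}, who also analyze curves of small energy in projective bundles. For log Calabi--Yau pairs, curves of arbitrary energy are treated in \cite{Po} by means of stabilizing divisors. Commuting circle actions near a divisor come from \cite{McL1}, and a relation between arc spaces and Floer theory is conjectured in \cite{BFLN}. Irie \cite{Ir} used products in Floer homology to bound the Hofer--Zehnder capacity.

Section 2 contains the definitions and the statements. In Section 3 we prove the compactness theorem and the capacity bound. In Section 4 we deduce the existence of closed orbits.

\section{Links of isolated singularities}

\subsection{Definition}

Let $(X,0)\subset(\C^N,0)$ be an irreducible complex analytic germ of dimension $n\geq2$ which is smooth away from $0$. By \cite{Ar} we may assume that it is algebraic.

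\begin{defn}
The \emph{link} $M$ is the intersection of $X$ with a small sphere centered at $0$, with the contact structure $\xi$ given by the complex tangencies. We denote its symplectization by $SM$.
\end{defn}

Up to contactomorphism the link depends only on the germ \cite{Va}.

\begin{example}
By \cite{KK}, every finitely presented group is the fundamental group of the link of an isolated singularity with $n=3$. In particular $H^1(M;\Q)$ can have any rank.
\end{example}

By Hironaka's theorem we can fix a projective resolution $\varpi:Y\to X$, an isomorphism over $X\setminus\{0\}$, with the following properties:
\begin{itemize}
\item $E=\varpi^{-1}(0)=E_1\cup\dots\cup E_m$ is a simple normal crossings divisor;
\item the maximal ideal of $0$ pulls back to an invertible ideal;
\item there are integers $w_i\geq1$ such that $-W$ is $\varpi$-ample, where $W=\sum w_iE_i$.
\end{itemize}
We write $J_0$ for the complex structure of $Y$. A \emph{meridian} of $E_i$ is the boundary of a small holomorphic disc transverse to $E_i$ at a point which lies on no other component. It defines a free homotopy class in $M$. Let $\Gamma$ be the finite set which consists of these $m$ classes and the trivial class.

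\subsection{Slow Hamiltonians and degenerate discs}

\begin{defn}
A compactly supported smooth function $F:SM\to[0,\infty)$ is \emph{slow} if its Hamiltonian flow has no non-constant closed orbit, simple or not, of period at most $1$ whose free homotopy class lies in $\Gamma$. For a compact set $S\subset SM$ we put
\[
c_\Gamma(S)=\sup\{\max F: F\text{ is slow and supported in }S\}.
\]
\end{defn}

The Hofer--Zehnder capacity of the interior of $S$ is at most $c_\Gamma(S)$. If $F$ is slow, then so is $\tau F$ for $0\leq\tau\leq1$.

Let $\Delta$ be the closed unit disc and fix $p>2$. The holomorphic maps $u:\Delta\to Y$ of class $W^{1,p}$ form a separable Banach manifold $\mathcal H$, whose tangent space at $u$ consists of the holomorphic sections of $u^*TY$.

\begin{defn}
Fix $i$. A disc $u\in\mathcal H$ has \emph{type} $0$ if it avoids $E$. It has \emph{type} $1$ if it avoids $E_j$ for $j\neq i$ and meets $E_i$ exactly at $0\in\Delta$, transversally. We call $u$ \emph{degenerate of type} $(\epsilon,A)$ if $u(\partial\Delta)\cap E=\emptyset$ and $u$ is the principal component of a Gromov limit of discs of type $\epsilon$, where the convergence is smooth near $\partial\Delta$, at least one bubble forms, and the bubbles have total class $A\in H_2(Y)$.
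\end{defn}

\subsection{Main Results}

\begin{thm}\label{thm:weinstein}
Let $(M,\xi)$ be the link of an isolated singularity. Then every contact form for $\xi$ has a closed Reeb orbit which is contractible or, up to orientation, freely homotopic to a meridian. Some iterate of this orbit is null-homologous in $M$.
\end{thm}

\begin{thm}\label{thm:capacity}
Under the same assumption, $c_\Gamma(S)<\infty$ for every compact set $S\subset SM$.
\end{thm}

Both theorems rest on the following description of curves near the singular point.

\begin{thm}\label{thm:discs}
The degenerate discs of type $(\epsilon,A)$ are contained in a countable union of submanifolds of $\mathcal H$, each of finite real codimension at least $2\left(1+\epsilon-c_1(A)\right)$.
\end{thm}

This is the codimension that a formal index count predicts. The content of the theorem is that it holds for the integrable structure $J_0$, although the bubbles may be multiply covered and obstructed.

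\section{Proof of main results}

After preparing a neighborhood of $E$, we proceed in four steps. We first prove Theorem \ref{thm:discs}. We then use it to define Floer homology in $SM$ at positive action, together with an operator $T_i$ for each $E_i$. Next we show that $T_i$ is nearly invertible for Hamiltonians supported near $E_i$. Finally we show that a slow Hamiltonian annihilates every $T_i$, and we compare the last two statements.

\subsection{A neighborhood of the exceptional divisor}

Let $s_W$ be a section of $\OO_Y(W)$ with divisor $W$. Since $-W$ is $\varpi$-ample, we can choose a Hermitian metric and a constant $C$ such that, for
\[
f=C|\varpi|^2+\frac1{4\pi}\log\|s_W\|^2,\qquad \lambda_0=-df\circ J_0,
\]
the form $\omega_0=d\lambda_0$ extends to a K\"ahler form near $E$.

\begin{lem}\label{lem:reg}
There is a smooth $1$-form $\beta$ near $E$ such that $\omega=\omega_0+d\beta$ tames $J_0$, and there are tubular neighborhoods of the $E_i$, identified with disc bundles in Hermitian line bundles $\pr:L_i\to E_i$, such that:
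\begin{itemize}
\item[(a)] in the $i$-th neighborhood, $E_j$ is the union of the fibers over $E_i\cap E_j$ for $j\neq i$;
\item[(b)] the rotation $\varphi_i^t$ of the fibers preserves $\omega$;
\item[(c)] the moment maps $\mu_i\geq0$, normalized to vanish on $E_i$, satisfy $\{\mu_i,\mu_j\}=0$ near $E_i\cap E_j$.
\end{itemize}
\end{lem}

\begin{proof}
By patching coordinate charts we get a Hermitian metric $g$ for which the conormal lines of the $E_j$ are mutually orthogonal, and a connection on $TY$ which preserves $TE_j$ along $E_j$ for every $j$. By a \emph{frame} for $E_i$ we mean such a connection, a complement $L_i$ of $TE_i$ which is tangent to $E_j$ along $E_i\cap E_j$ for $j\neq i$, and a metric on the normal bundle. Frames form a convex set, and $g$ provides one. The exponential map of a frame gives a tubular neighborhood satisfying (a), and hence a circle action $\varphi_i$ which preserves every $E_j$.

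We choose the frames by induction on $i$. Start with the frame given by $g$. For $j=1,\dots,i-1$ in turn, replace it near $E_j$ by its $\varphi_j$-average, interpolating with a cutoff function of the norm in $L_j$. For $l<j$, both $\varphi_j$ and this norm are $\varphi_l$-invariant near $E_l\cap E_j$. Therefore the invariance under $\varphi_l$ near $E_l$ is kept if the cutoff is supported close enough to $E_j$. In the end $\varphi_i$ commutes with $\varphi_j$ near $E_i\cap E_j$. Along $E_i\cap E_j$ the map $d\varphi_j^t$ is the identity on $TE_j\supset L_i$, so averaging does not change $L_i$ or its metric there. By shrinking the cutoffs we can thus make $d\varphi_i^t$ along $E_i$ as close to $g$-unitary as we like.

Now start with $\omega=\omega_0$, and for $i=1,\dots,m$ in turn replace $\omega$ by $\omega+d(k_i\beta_i)$. Here
\[
\beta_i=\int_0^1(1-t)(\varphi_i^t)^*\iota_{X_i}\omega\,dt,
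\]
$X_i$ generates $\varphi_i$, and $k_i$ is a logarithmic cutoff function of the norm $|v|$ in $L_i$, with small support and with $|v||dk_i|$ small. The form $\omega+d\beta_i$ is the $\varphi_i$-average of $\omega$, and $\beta_i=O(|v|)$. Hence the new form is $\varphi_l$-invariant near $E_l$ for all $l\leq i$, and it is $C^0$-close to a convex combination of $\omega$ and its average. Bounds of the form $\omega(\eta,J_0\eta)\geq c|\eta|^2$ and $|\omega|\leq c'$ are preserved by unitary maps, so they survive all $m$ steps up to small errors. This gives the taming condition and (b). Near $E_i\cap E_j$ the function $\omega(X_i,X_j)$ is locally constant and vanishes on $E_i$, which gives (c).
\end{proof}

Put $\lambda=\lambda_0+\beta$. For a compact surface $u$ with boundary outside $E$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int u^*\omega=\int_{\partial u}\lambda-\sum_jw_j\,(u\cdot E_j).
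\end{equation}
In particular $[\omega]$ is integral.

\begin{lem}\label{lem:end}
There are $T_0,c_0>0$ such that the following holds on $\{f\leq-T_0\}\setminus E$.
\begin{itemize}
\item[(a)] The Liouville field $Z$ of $\lambda$ satisfies $df(Z)>0$. The level sets of $f$, with the contact form $\lambda$, are contactomorphic to $M$ by a map isotopic to the inclusion.
\item[(b)] If $\chi>0$ and $0\leq\chi'\leq c_0\chi$, then $d(\chi(f)\lambda)$ tames $J_0$.
\end{itemize}
\end{lem}

\begin{proof}
In coordinates adapted to $E$, each function $(1-t)f+t\log|\varpi|^2$, $0\leq t\leq 1$, has the form $\sum a_j\log|z_j|$ plus a smooth function, with $a_j>0$. So its differential tends to infinity at $E$. Its low level sets are therefore regular, and they are strictly pseudoconvex. By Gray's theorem the low level sets of $f$, with the form $\lambda_0$, are contactomorphic to $M$. The forms $\omega_t=\omega_0+t\,d\beta$ tame $J_0$ uniformly, and the Liouville field $Z_t$ of $\lambda_0+t\beta$ satisfies
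\[
df(Z_t)=\omega_t(Z_t,J_0Z_t)-t\beta(J_0Z_t).
\]
This is positive near $E$, because $|Z_t|\to\infty$ there. A second application of Gray's theorem proves (a). For (b), note that
\[
(df\wedge\lambda)(\eta,J_0\eta)=df(\eta)^2+df(J_0\eta)^2+(df\wedge\beta)(\eta,J_0\eta)\geq-C'|\eta|^2 .\qedhere
\]
\end{proof}

In the symplectic arguments below, $Y$ denotes the compact neighborhood $\{f\leq-T_0\}$ of $E$ with a positive cylindrical end attached, and $V=Y\setminus E$. For a number $T>T_0$, to be fixed in Section \ref{sub:slow}, choose $\chi$ as in (b) with $\chi=1$ on $[-T,\infty)$ and $\chi\to0$ at $-\infty$. Put
\[
\Theta=\chi(f)\lambda .
\]
Along a flow line of $Z$, the form $\Theta$ is a multiple of a fixed contact form, and the factor increases from $0$ to $\infty$. Thus $(V,\Theta)$ is the symplectization $SM$. If we instead use a function $\chi_1$ as in (b) which equals a constant $\kappa>0$ near $-\infty$, then $d(\chi_1(f)\lambda)$ extends to a symplectic form on $Y$.

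We will interpolate between tame almost complex structures by a standard device. If $I$ is a convex combination of such structures, then
\[
\frac1\pi\int_0^\pi(\cos\theta+I\sin\theta)^{-1}(-\sin\theta+I\cos\theta)\,d\theta
\]
is a tame almost complex structure. It equals $I$ when $I^2=-1$, and it preserves every $I$-invariant subspace.

\subsection{Degeneration of discs}

\begin{proof}[Proof of Theorem \ref{thm:discs}]
Since $\mathcal H$ is second countable, it is enough to work near one degenerate disc $u$. Let $\OO$ be the Banach algebra of holomorphic $W^{1,p}$ functions of $z\in\Delta$, and let $g_0=\varpi\circ u\in\OO^N$.

\textbf{Step 1: a product chart.} We follow Drinfeld's argument \cite{Dr}. Choose linear coordinates $(x,y)\in\C^n\times\C^{N-n}$ and polynomials $G=(G_1,\dots,G_{N-n})$ vanishing on $X$ such that, for $B=\partial G/\partial y$, the function $\det B$ vanishes at $0$ and has no zero on $g_0(\partial\Delta)$. For this, take generic coordinates and generic combinations of generators of the product of the ideal of $X$ with the maximal ideal of $0$. At each point of the circle $g_0(\partial\Delta)\subset X\setminus\{0\}$ the bad choices have real codimension two, so a generic choice works on the whole circle. Near this circle $\{G=0\}$ coincides with $X$. Hence a map $g\in\OO^N$ close to $g_0$ takes values in $X$ if and only if $G(g)=0$.

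Write $g_0=(x_0,y_0)$ and $\det B(g_0)=q_0e_0$, where $q_0$ is a monic polynomial of degree $d$ with all roots in the open disc and $e_0$ is a unit of $\OO$. Fix a large integer $k$. For a monic polynomial $q$ close to $q_0$, every $g=(x,y)$ can be written uniquely as
\[
x=x_0+\bar x+z^kq^2\xi,\qquad y=y'+z^kq\eta,\qquad y'=y_0+\bar y,
\]
where $\bar x$ and $\bar y$ are polynomial vectors of degrees less than $k+2d$ and $k+d$, and $\xi,\eta$ have entries in $\OO$. Consider the divisibility conditions
\begin{equation}\label{eq:div}
\det B(x,y')=qe,\qquad \operatorname{adj}B(x,y')\,G(x,y')=z^kq^2R,
\end{equation}
where $e$ and the entries of $R$ are required to lie in $\OO$. These conditions do not depend on $\xi$. They define an analytic set $\mathcal Y$ in a neighborhood of $(q_0,0,0)$ in the finite dimensional space of triples $(q,\bar x,\bar y)$. When they hold, Taylor's formula shows that $G(x,y)=0$ is equivalent to
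\[
R+e\eta+(\text{terms of degree at least two in }\eta)=0 .
\]
At the base point $R=0$ and $e=e_0$. By the implicit function theorem this equation has a unique small solution $\eta$, which depends holomorphically on $(q,\bar x,\bar y,\xi)$.

Conversely, let $g$ be close to $g_0$ with $G(g)=0$. Let $q$ be the monic polynomial with the same zeros as $\det B(g)$ in $\Delta$. It depends holomorphically on $g$, and \eqref{eq:div} holds by Taylor's formula. We have thus identified the discs in $X$ near $g_0$ with $\mathcal Y\times\Omega$, where $\Omega$ is a ball in $\OO^n$, by maps which are holomorphic in both directions.

Let $\mathcal T\subset\mathcal Y$ be a complex submanifold. On $\mathcal T\times\Omega$ the map $g\mapsto x\in\OO^n$ is Fredholm of complex index $\dim\mathcal T-n(k+2d)$. Its derivative is injective, because $\delta x=0$ implies $B\,\delta y=0$. Hence its image is locally a submanifold of complex codimension
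\begin{equation}\label{eq:codim}
n(k+2d)-\dim\mathcal T .
\end{equation}

\textbf{Step 2: the discs of type $\epsilon$.} For large $l$ the divisor $-lW$ is $\varpi$-very ample and the divisors $-lW-E_j$ are $\varpi$-generated. Their sections define ideals $\mathfrak a$ and $\mathfrak a_j$ of functions on $X$ which vanish only at $0$. The lift of a disc $g$ to $Y$ meets $E_j$ at $0\in\Delta$ with multiplicity $\operatorname{ord}_0(g^*\mathfrak a_j)-\operatorname{ord}_0(g^*\mathfrak a)$. So the lift has type $0$ if and only if $g$ has no zero. It has type $1$ if and only if
\[
\operatorname{ord}_0(g^*\mathfrak a)=lw_i,\qquad \operatorname{ord}_0(g^*\mathfrak a_j)=lw_i+\delta_{ij}\quad\text{for all }j,
\]
and $z^{-o_i}g$ has no zero, where $o_i$ is the order of the maximal ideal along $E_i$. Since $\det B(0)=0$, every zero of $g$ is a root of $q$. For large $k$ all these conditions therefore depend only on $g$ modulo $z^kq$, that is, only on the point of $\mathcal Y$. Having a common root with a monic polynomial is an algebraic condition. It follows that the discs of type $\epsilon$ correspond to $(\mathcal Y_1\setminus\mathcal Y_2)\times\Omega$ for certain analytic sets $\mathcal Y_2\subset\mathcal Y_1\subset\mathcal Y$.

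On this set the lift to $Y$ depends holomorphically on $g$, because it is given by the generators of $g^*\mathfrak a$ divided by a fixed power of $z$. In particular no bubble can form along a sequence which converges within this set.

\textbf{Step 3: the dimension count.} For a disc $u'$ in $Y$ with boundary close to that of $u$, let $\nu(u')$ be its intersection number with the zero divisor of the holomorphic form $dx_1\wedge\dots\wedge dx_n$ on $Y$. The derivative at $u'$ of the map $x:\mathcal H\to\OO^n$ is injective, and its cokernel has dimension $\nu(u')$.

Let $u'$ be a degenerate disc of type $(\epsilon,A)$ close to $u$, and let $u_l$ be a sequence of discs of type $\epsilon$ converging to it. Then $\varpi\circ u_l\to\varpi\circ u'$ in $\OO^N$, and $\nu(u_l)=\nu(u)-c_1(A)$ for large $l$. After passing to a subsequence, the corresponding points of $\mathcal Y$ lie in one irreducible component $\mathcal C$ of $\mathcal Y_1$, and outside $\mathcal Y_2$. By Step 2 their limit lies in $\mathcal C\cap\mathcal Y_2$.

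Take a smooth point of $\mathcal C$ close to the point given by $u_l$. There the tangent vectors to $\mathcal C\times\Omega$ lift to tangent vectors of $\mathcal H$. If $\epsilon=1$, these are in addition tangent to $E_i$ at $z=0$. By \eqref{eq:codim},
\[
n(k+2d)-\dim\mathcal C\geq\nu(u)-c_1(A)+\epsilon .
\]
The set $\mathcal C\cap\mathcal Y_2$ is a countable union of manifolds $\mathcal T$ of dimension less than $\dim\mathcal C$, and there are only countably many $\mathcal C$. By \eqref{eq:codim} again, $x(u')$ lies in one of countably many submanifolds of $\OO^n$ of finite complex codimension at least $\nu(u)-c_1(A)+\epsilon+1$. Near $u$ the derivative of $x:\mathcal H\to\OO^n$ has corank $\nu(u)$. So the preimage of each of these is locally contained in a submanifold of $\mathcal H$ of real codimension at least $2(1+\epsilon-c_1(A))$.
\end{proof}

\subsection{Compactness and Floer homology}\label{sub:floer}

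All Hamiltonians are compactly supported in $V$, and all complexes are ungraded with coefficients in $\Z/2$. We use the conventions
\[
\iota_{X_H}d\Theta=dH,\qquad \A_H(\gamma)=\int_\gamma\Theta+\int_0^1H_t(\gamma(t))\,dt,\qquad \|H\|=\int_0^1\max H_t\,dt .
\]
The \emph{spectrum} of $H$ is the set of actions of its $1$-periodic orbits. It is compact and nowhere dense, and it contains $0$. We only use orbits of action greater than some $b>0$, and a small perturbation makes them non-degenerate. As usual, the ends of action windows are taken outside the spectra, and we suppress the arbitrarily small errors caused by perturbations.

An almost complex structure on $Y$ is \emph{admissible} if it equals $J_0$ near $E$, is tamed by $d\Theta$ on $V$, and is cylindrical of contact type at positive infinity. A \emph{Floer datum} consists of:
\begin{itemize}
\item a sphere $\Sigma$ with one negative end (the output) and at most two positive ends (the inputs);
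\item a family of admissible structures on $Y$ parametrized by $\Sigma$, and a Hamiltonian-valued $1$-form $K$ on $\Sigma$, both standard on the ends;
\item at most one marked point $z_0\in\Sigma$, labelled by an index $i$.
\end{itemize}
A \emph{solution} is a map $u:\Sigma\to Y$ with $(du-X_K)^{0,1}=0$ which converges to orbits $\gamma_j$ at the inputs and $\gamma$ at the output, avoids $E$ outside $z_0$, and is a disc of type $1$ around $z_0$. Let $\|R_K\|$ be the integral over $\Sigma$ of the maximum of the curvature term of $K$. The energy identity gives
\begin{equation}\label{eq:energy}
0\leq\mathcal E(u)\leq\sum_j\A(\gamma_j)-\A(\gamma)+\|R_K\| .
\end{equation}
The marked point does not contribute, since the integral of $\Theta$ over a small circle around it tends to zero. The same inequality holds for the pieces obtained by cutting $\Sigma$ along circles in its ends.

For given data, choose $\chi_1$ to agree with $\chi$ outside a neighborhood of $E$ on which $K=0$ and $J=J_0$. Then $\omega'=d(\chi_1(f)\lambda)$ is a symplectic form on $Y$ which tames the data. By \eqref{eq:stokes}, the $\omega'$-energy of a solution is $\mathcal E(u)-\kappa w_i$ if there is a marked point, and $\mathcal E(u)$ otherwise.

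We call windows $(b_j,t_j)$ at the inputs and $(b,t)$ at the output \emph{compatible} if $b,b_j>0$ and
\[
t\geq\|R_K\|+\sum_jt_j,\qquad b\geq\|R_K\|+b_j+\sum_{l\neq j}t_l\quad\text{for each }j .
\]

\begin{prop}\label{prop:compact}
For generic data, the moduli spaces of solutions of dimension at most one, with asymptotic orbits in compatible windows, are compact up to the breaking of Floer cylinders in $V$ along orbits in these windows. The same holds for Floer cylinders modulo translation, and for one-parameter families of data, including the families which glue two data with compatible windows.
\end{prop}

\begin{proof}
Let $u_l$ be a sequence of solutions. By the maximum principle it stays in a compact part of $Y$, so we can apply Gromov compactness with the form $\omega'$. By \eqref{eq:stokes} and positivity of intersections, every sphere bubble lies in $E$.

By \eqref{eq:energy}, the actions of the circles of $u_l$ in any end or gluing neck lie in the corresponding window. In particular they are bounded away from zero. Suppose that a Floer component of the limit is not contained in $E$. Then the same bounds hold for almost all circles in its ends. Such an end cannot converge to a point of $E$. Indeed, the component would then extend holomorphically over the puncture, and the action of its circles would tend to zero because $\chi(f)\to0$. So each end converges to a non-degenerate orbit in the window. Starting from the output and proceeding inductively, we see that the limit is an ordinary broken solution, no Floer component of which lies in $E$, with bubbles in $E$ attached.

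A component which carries no bubbles is a solution, by positivity of intersections. Let $u$ be a component which carries bubbles, of total class $A$. Surround the finitely many points of $u^{-1}(E)$ by disjoint coordinate discs, taken from a countable family, which $u$ maps into the region where $K=0$ and $J=J_0$. If $u$ contains the marked point, center one of the discs there. On each disc with bubbles, $u$ is degenerate in the sense of Theorem \ref{thm:discs}. If the marked point carries no bubble, it satisfies the codimension two condition $u(z_0)\in E_i$. So the restriction of $u$ to the discs lies in one of countably many submanifolds of codimension at least $2(1+\epsilon-c_1(A))$, where $\epsilon$ is the number of marked points on $u$.

We perturb the data only in a compact subset of $V$ which contains the orbits in its interior. For Floer cylinders we perturb $J_t$ as in \cite{FHS}; note that trivial cylinders do not meet $E$. For other data we perturb $K$, with decay along the ends. We claim that the restriction map from the universal moduli space of unconstrained curves in $Y$ to the product of the spaces $\mathcal H$ has a derivative with dense image. Let $\ell$ be a functional which annihilates this image. Since the universal linearized operator is onto, there is an $\eta$ which annihilates all perturbations and satisfies $\ell(\xi|_{\text{discs}})=\langle\eta,D_u\xi\rangle$ for all sections $\xi$. Outside the discs $\eta$ solves $D_u^*\eta=0$ and vanishes on an open set, so it vanishes there identically. Hence $\ell(\xi|_{\text{discs}})=0$ whenever $\xi$ is holomorphic on the discs. This proves the claim.

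The restriction map is thus transverse to every submanifold of finite codimension. By the Sard--Smale theorem, for generic data the possible $u$ are covered by countably many manifolds of dimension at most
\[
\bigl(\operatorname{ind}(u)+2c_1(A)-2\epsilon\bigr)-2,
\]
where the index includes the parameter if there is one. The number in parentheses is the contribution of $u$ and its bubbles to the dimension of the original moduli space. This contribution is therefore at least $2$. For a Floer cylinder it is at least $3$, by translation invariance. All other components contribute non-negatively. So no bubbling occurs in the stated dimensions.
\end{proof}

Gluing along non-degenerate orbits takes place away from $E$ and is standard. Proposition \ref{prop:compact} therefore gives, by the usual cobordism arguments \cite{PSS,Sc,FS}, the following structures.
\begin{itemize}
\item (F1) For $0<b<t\leq\infty$ there are groups $HF^{(b,t)}(H)$, independent of $J$ and split by free homotopy classes. They come with the natural maps between windows and the long exact sequences. We write $Q^b(H)=HF^{(b,\infty)}(H)$. The continuation map from $H$ to $H'$ shifts windows by $\|H'-H\|$.
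\item (F2) For $t>\|H\|$, the plane defines a class $\ee_H\in HF^{(b,t)}(H)$ in the trivial homotopy class. The plane with a marked point defines a class $\dd^i_H$ in the homotopy class of the meridian of $E_i$. Both are preserved by the maps in (F1).
\item (F3) The cylinder with a marked point defines an operator $T_i$ on $HF^{(b,t)}(H)$.
\item (F4) Let $H\#H'$ denote concatenation in time. The pair of pants with zero curvature defines a product
\[
HF^{(b,t)}(H)\otimes HF^{(b',t')}(H')\longrightarrow Q^{b''}(H\#H'),\qquad b''\geq\max(b+t',\,b'+t).
\]
On chains, the action of a product is at most the sum of the actions. We have
\[
\ee_H\cdot\ee_{H'}=\ee_{H\#H'},\qquad T_i(y)\cdot\ee_{H'}=y\cdot\dd^i_{H'} .
\]
The last identity is obtained by moving the marked point in the glued surface.
\end{itemize}

We define spectral numbers
\[
c(H)=\inf\{b>0:\ee_H=0\text{ in }Q^b(H)\},\qquad c_i(H)=\inf\{b>0:\dd^i_H=0\text{ in }Q^b(H)\}.
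\]
By (F1) and (F2) we have $c(H)-c(H')\leq\|H-H'\|$, and the same holds for $c_i$. So both are monotone and $C^0$-continuous. Moreover $c(H)$ is the action of a contractible orbit, and $c_i(H)$ is zero or the action of an orbit in the meridian class.

Since spectra are nowhere dense, $c$ is constant along any path of Hamiltonians with constant spectrum. Hence it is unchanged by homotopies of the Hamiltonian isotopy with fixed ends, and by cyclic permutations of a concatenation. For $R>0$ let $H_R$ be $R$ times the push-forward of $H$ by the Liouville flow at time $\log R$. The same argument gives
\begin{equation}\label{eq:scale}
c(H_R)=R\,c(H).
\end{equation}

\begin{lem}\label{lem:slow}
If $F$ is slow, then $c(F)=\max F$ and $c_i(F)=0$ for all $i$.
\end{lem}

\begin{proof}
For $0<\tau\leq1$, the numbers $c(\tau F)/\tau$ and $c_i(\tau F)/\tau$ are critical values of $F$ and depend continuously on $\tau$. By Sard's theorem they are constant.

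Let $F_0\leq F$ be a radial bump function in a small Darboux ball with $\max F_0$ close to $\max F$. For small $\tau$ the curves which define $c(\tau F_0)$ have small energy, so by the monotonicity lemma they stay in a slightly larger Darboux ball. The standard computation in $\C^n$ \cite{FS} then gives $c(\tau F_0)=\tau\max F_0$. This proves the first assertion.

A plane with a marked point for $\tau F$, asymptotic to $\gamma$, has $\omega'$-energy at most $\tau\max F-\kappa w_i-\A(\gamma)$, where $\kappa$ can be chosen independently of $\tau$. For small $\tau$ there is thus no such plane with $\A(\gamma)>0$, and $c_i(\tau F)=0$.
\end{proof}

\subsection{Curves of small energy}

\begin{prop}\label{prop:local}
Each $E_i$ has a neighborhood $N_i$, independent of $T$, with the following property. If $H$ is supported in $N_i\cap\{f>-T\}$ and $b\geq3w_i+1$, then $\ee_H\in Q^b(H)$ lies in the image of $T_i$.
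\end{prop}

\begin{proof}
Write $w=w_i$ and $L=L_i$. After a change of time we may assume that $H_t=0$ for $t$ near $0$.

\textbf{Step 1: a ruled model.} By Lemma \ref{lem:reg}(b), $L$ is $\omega$-orthogonal to $E_i$ along the zero section. Rescale its metric so that its area form is $\omega|_L$. Let $\rho=\pi|v|^2$, let $\vartheta$ be a connection form of period one, and let $\omega_i=\omega|_{E_i}$. Near the zero section we have
\[
\omega=\pr^*\omega_i+d(\rho\vartheta)+d\psi,\qquad \psi=O(|v|^2),\quad d\psi=O(|v|).
\]
Let $P\to E_i$ be the $\mathbb P^1$-bundle which completes $L$, with zero section $B_0$ and section at infinity $B_\infty$. Let $D\subset P$ be the union of $B_0$, $B_\infty$ and the sets $\pr^{-1}(E_i\cap E_j)$, $j\neq i$. Let $J_P$ be the almost complex structure which is standard on the fibers and lifts $J_0|_{E_i}$ on the horizontal spaces. It preserves all components of $D$.

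Choose a function $h$ with $h'>0$, $h(x)=x$ for $x\leq2$ and $h(x)=4-1/x$ for large $x$. Choose a cutoff function $k$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The closed forms
\[
\omega^s=\pr^*\omega_i+d\bigl(s\,h(\rho/s)\vartheta\bigr)+d\bigl(k(\rho/s)\psi\bigr)
\]
extend smoothly to $P$, and the last term is $O(\sqrt s)$. So there is a small $s_0>0$ such that for $s\leq2s_0$ the form $\omega^s$ tames $J_P$ and is at least $\frac34\pr^*\omega_i$ on complex lines. It equals $\omega$ on $\{\rho\leq s\}$, and the fibers have area $4s$. Since $[\omega_i]$ is integral, every $J_P$-holomorphic sphere of area at most $1/2$ lies in a fiber.

The set $\{\rho\leq s\}\setminus D$ is a deformation retract of $P\setminus D$. Hence $\lambda$ extends from it to a primitive $\lambda^s$ of $\omega^s$ on $P\setminus D$. For a surface $u$ which meets $D$ only in $B_0\cup B_\infty$ and away from its boundary,
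\begin{equation}\label{eq:stokesP}
\int u^*\omega^s=\int_{\partial u}\lambda^s-w\,(u\cdot B_0)+(w+4s)(u\cdot B_\infty).
\end{equation}
By the monotonicity lemma there is $\hbar\in(0,\frac12)$ such that any connected $J_P$-holomorphic curve which passes through $\{\rho=s_0/2\}$ and has its boundary in $\{\rho\leq s_0/4\}\cup\{\rho\geq s_0\}$ has $\omega$-area at least $\hbar$ in between. Choose $\delta<s_0/4$ so that $\sigma=4\delta$ satisfies $6\sigma<\hbar$, and put $N_i=\{\rho<\delta\}$. A window is called \emph{short} if it has length less than $\hbar$ and lies above $2w$.

\textbf{Step 2: Floer theory in short windows.} We consider two settings. The first is $(Y,\omega)$, with any tame structures which preserve all the $E_j$ and are cylindrical at infinity. The second is $(P,\omega^\delta)$, with small perturbations of $J_P$ supported near the support of $H$. We count cylinders for $H$ between short windows, of energy less than $\hbar$. They are required to avoid the divisor, except for at most one transverse intersection with $B_0=E_i$ and, in $P$, at most one with $B_\infty$, at prescribed marked points.

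In a Gromov--Floer limit of such cylinders there is no non-constant sphere in $Y$. In $P$ every such sphere represents a positive multiple of the fiber class. Thus all contributions to the intersection numbers with the components of the divisor are non-negative, and their totals are $0$ or $1$. If an end of a Floer component converged to a point of the divisor, then by \eqref{eq:stokes} and \eqref{eq:stokesP} the action of its circles would tend to a number at most $w+\sigma<2w$. This is impossible. A fiber bubble uses up the intersections with both $B_0$ and $B_\infty$, so it occurs only when two marked points collide. Apart from this case, we have compactness up to ordinary breaking.

It follows that the Floer groups of short windows, and the operators defined by one marked point, are defined in both settings and are invariant under homotopies of the structures.

Take first a structure on $Y$ which equals $J_0$ on $\{f\leq-T_0\}$ away from a neighborhood of the support of $H$. It is tamed by both $\omega$ and $d\Theta$, and we recover the complexes of Section \ref{sub:floer}. By \eqref{eq:stokes}, the chain map $T_i$ then lowers the action by at least $w$, for solutions of any energy. Take next a structure which equals $J_P$ on $\{\rho\leq s_0\}$, up to a small perturbation near the support of $H$. By the choice of $\hbar$ all curves for short windows stay in $\{\rho<s_0\}$. The same holds for the curves in $P$ which avoid $B_\infty$, because by \eqref{eq:stokesP} they have the same energy for $\omega^\delta$ and for $\omega^{s_0}$. Consequently, for a short window $(b,t)$, the map
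\[
T_i:HF^{(b+w,\,t+w)}(H)\longrightarrow HF^{(b,t)}(H)
\]
can be computed in $P$. By \eqref{eq:stokesP}, a marked point on $B_\infty$ defines a second map
\[
T':HF^{(b,t)}(H)\longrightarrow HF^{(b+w+\sigma,\,t+w+\sigma)}(H).
\]

\textbf{Step 3: both compositions of $T_i$ and $T'$ are the natural maps which shift windows by $\sigma$.} Consider cylinders in $P$ which meet $B_0$ at $z=0$ and $B_\infty$ at $z=\theta$, where $z=s+\sqrt{-1}\,t$ and $\theta\in\R\setminus\{0\}$. The limits $\theta\to\pm\infty$ give the two compositions. We choose the data so that on a fixed disc around $z=0$ the equation is the Cauchy--Riemann equation of $J_P$.

For small $\theta$ let $\phi_\theta$ be a function which equals $z/(z-\theta)$ on a smaller disc and $1$ outside the fixed disc. We choose it so that on the annulus in between it is nowhere zero, smooth in $\theta$, and equal to $1$ for $\theta=0$. Fiberwise division by $\phi_\theta$ turns our cylinders into maps to $P\setminus D$. These solve an equation which depends smoothly on $\theta$, and which for $\theta=0$ is the continuation equation from $H$ to itself.

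If $\theta\to0$ along a sequence of solutions, then by Step 2 the only bubble is one fiber at $z=0$. The projections to $E_i$ converge smoothly near $z=0$. The divided sections are holomorphic on the smaller disc and converge on its boundary, so they converge inside as well. Thus the parametrized moduli space extends smoothly and properly over $\theta=0$, where it defines the continuation map. This proves the assertion of Step 3.

\textbf{Step 4: from short windows to long ones.} Let $\mathcal K$ be the filtered mapping cone of the chain map $T_i$ from the window $(3w,\infty)$ to the window $(2w,\infty)$, with the filtration of the source lowered by $w$. By Step 3, on short windows the kernel and the cokernel of $T_i$ are killed by the shift by $\sigma$. By the long exact sequence, the homology of $\mathcal K$ in a short window is killed by the shift by $2\sigma$.

A finite dimensional filtered complex over a field is a direct sum of single cycles and of pairs of generators one of which is the boundary of the other. Consider a generator of such a decomposition of $\mathcal K$ at a level $a>2w+3\sigma$. If it had no partner within distance $3\sigma$, it would give a non-zero class in the window $(a-3\sigma,a+\sigma)$ which survives in $(a-\sigma,a+3\sigma)$. So every such generator has a partner within distance $3\sigma$. It follows that the map
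\[
H\bigl(\mathcal K^{(b'-3\sigma,\infty)}\bigr)\longrightarrow H\bigl(\mathcal K^{(b',\infty)}\bigr)
\]
vanishes for $b'\geq2w+1$. The class $\ee_H\in Q^{b'}(H)$ comes from $Q^{b'-3\sigma}(H)$, so it maps to zero in the homology of the cone. Hence $\ee_H=T_i(y)$ in $Q^{b'}(H)$ for some $y\in Q^{b'+w}(H)$. Taking $b'=b-w$ and projecting this equation to $Q^b(H)$ proves the proposition.
\end{proof}

\subsection{The capacity bound}\label{sub:slow}

\begin{lem}\label{lem:piece}
Let $H$ be supported in $N_i\cap\{f>-T\}$. There is a constant $t$, depending only on $H$, such that every slow $F$ with $\max F\geq t$ satisfies
\[
c(H\#F)\leq\max F+3w_i+2 .
\]
\end{lem}

\begin{proof}
Choose $b\in(3w_i+1,3w_i+2)$ outside the spectrum of $H$. Let $t$ exceed $b$, $\|H\|$ and the spectrum of $H$, so that $Q^b(H)=HF^{(b,t)}(H)$. By Proposition \ref{prop:local}, $\ee_H=T_i(y)$ in this group.

Put $a=\max F$ and let $\eta>0$ be small. By Lemma \ref{lem:slow}, $\dd^i_F=0$ in $Q^\eta(F)$. Since $F$ has no orbit of action greater than $a$ in the meridian class, we also have $\dd^i_F=0$ in $HF^{(\eta,a+\eta)}(F)$. Because $a\geq t$, the product (F4) is defined with values in $Q^{a+b+\eta}(H\#F)$, and there
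\[
\ee_{H\#F}=T_i(y)\cdot\ee_F=y\cdot\dd^i_F=0 .\qedhere
\]
\end{proof}

We have no Floer complex at action zero, so the triangle inequality for $c$ is not automatic. The following special case is enough.

\begin{lem}\label{lem:triangle}
Let $H,H'\geq0$ be autonomous and Poisson commuting. If $F$ is slow and $\max F$ is large enough in terms of $H$ and $H'$, then
\[
c\bigl((H+H')\#F\bigr)\leq c\bigl(H\#\tfrac12F\bigr)+c\bigl(H'\#\tfrac12F\bigr).
\]
\end{lem}

\begin{proof}
Put $a=\max F$, $K=\frac12F\#H$ and $K'=H'\#\frac12F$. By the invariance properties of $c$, the claim is that $c(K\#K')\leq c(K)+c(K')$.

Let $t_0=\|K\|+1$ and $t=t_0+\|H\|$. The natural map $Q^{t_0}(K)\to Q^t(K)$ factors by continuation through $Q^{t_0}(\frac12F\#0)$. Since $\frac12F$ is slow and $t_0>a/2$, this map vanishes in the trivial homotopy class.

Take $b$ slightly larger than $c(K)$. The class $\ee_K\in HF^{(b,t_0)}(K)$ vanishes in $Q^b(K)$, so it comes from $Q^{t_0}(K)$ under the connecting homomorphism. By naturality it vanishes in $HF^{(b,t)}(K)$. Hence for small $\eta>0$ the class $\ee_K\in HF^{(\eta,t)}(K)$ is represented by a cycle of action less than $b$. Define $t'$ and $b'$ for $K'$ in the same way.

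By monotonicity and Lemma \ref{lem:slow} we have $b+b'>a$, whereas $t$ and $t'$ exceed $a/2$ only by constants. For large $a$ the product of $HF^{(\eta,t)}(K)$ and $HF^{(\eta,t')}(K')$ is therefore defined with values in $Q^{b+b'}(K\#K')$. It vanishes on the two cycles for action reasons. So $\ee_{K\#K'}=0$ in this group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capacity}]
We first choose $T$. Take $\delta_1>0$ so small that $\{\mu_i\leq2\delta_1\}\subset N_i$ for all $i$, and that the $\mu_i$ Poisson commute on the overlaps of these sets. Choose a level set of $f$ inside $\bigcup_i\{\mu_i<\delta_1\}$. Let $r$ be the Liouville coordinate which equals $1$ on it, and let $S_0=\{r_0^{-1}\leq r\leq r_0\}$ be a compact shell contained in $\bigcup_i\{\mu_i<\delta_1\}\setminus E$. Put
\[
H_i=k_1(\mu_i)\prod_jk_2(\mu_j).
\]
Here $k_1,k_2\geq0$; the function $k_1$ equals $1$ on $[0,\delta_1]$ and vanishes from $\frac32\delta_1$ on; the function $k_2$ vanishes near $0$ and equals $1$ outside a very small interval. The factors are extended by constants. The functions $H_i$ Poisson commute, each $H_i$ is compactly supported in $N_i\setminus E$, and $\sum_iH_i\geq1$ on $S_0$. We fix $T$ so that their supports lie in $\{f>-T\}$. Then $r$ extends to a radial coordinate on $(V,\Theta)=SM$.

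Suppose that $c_\Gamma(S)=\infty$. For an autonomous $H\geq0$ define
\[
\zeta(H)=\limsup_{\max F\to\infty}\bigl(c(H\#F)-\max F\bigr)\in[0,\|H\|],
\]
where $F$ runs over the slow functions supported in $S$. The functional $\zeta$ is monotone. By Lemma \ref{lem:triangle} it is subadditive on commuting functions. Rescaling preserves slowness, and Lemma \ref{lem:piece} puts no condition on the support of $F$. So \eqref{eq:scale} gives
\begin{equation}\label{eq:piece}
\zeta\bigl((\tau H_i)_R\bigr)\leq R\,(3w_i+2)\qquad\text{for all }\tau,R>0 .
\end{equation}

Choose functions $g_1,\dots,g_N\geq0$ of $r$ whose sum $g$ equals $1$ near $S$, such that $g_l$ is supported in the image of $S_0$ under the Liouville flow at some time $\log R_l$. For any $\tau>0$, the function $\tau g_l$ is bounded above by $\sum_i(\tau'H_i)_{R_l}$ for a suitable $\tau'$. Applying subadditivity first to the $g_l$ and then to the $H_i$, we get from \eqref{eq:piece}
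\begin{equation}\label{eq:bounded}
\zeta(\tau g)\leq\sum_l\zeta(\tau g_l)\leq\sum_{l,i}R_l\,(3w_i+2).
\end{equation}
The right hand side does not depend on $\tau$.

On the other hand $\zeta(\tau g)=\tau$. To see this, let $F$ be slow and supported in $S$, and let $a=\max F$ exceed the spectra of all $\tau'g$ with $0\leq\tau'\leq\tau$. By Lemma \ref{lem:slow} and monotonicity, $c(\tau'g\#F)\geq a$. So this number is the action of a contractible orbit in the support of $F$. There $g$ is constant and $F$ is slow, so $c(\tau'g\#F)-\tau'$ is a critical value of $F$. It is continuous in $\tau'$, hence constant, and it equals $a$ at $\tau'=0$. Thus $\zeta(\tau g)=\tau$, which contradicts \eqref{eq:bounded} for large $\tau$.
\end{proof}

\section{Closed characteristics}

\subsection{Reeb orbits on the link}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Let $\alpha$ be a contact form for $\xi$, and identify $SM$ with $((0,\infty)\times M,\,r\alpha)$. The non-constant closed orbits of a function $F=h(r)$ are closed Reeb orbits of $\alpha$, traversed in one of the two directions. If none of these belonged to $\Gamma$, then every such $F\geq0$ supported in $[1,2]\times M$ would be slow. This contradicts Theorem \ref{thm:capacity}.

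It remains to show that meridians are torsion classes in $H_1(M;\Z)$. Consider the exact sequence
\[
H_2(Y)\longrightarrow H_2(Y,V)=\Z^m\longrightarrow H_1(V).
\]
The first map is $A\mapsto(A\cdot E_i)_i$, and the second sends the standard basis to the meridians. By the negativity lemma \cite[Lemma 3.39]{KM}, applied over the normalization of $X$, an exceptional divisor which has degree zero on all contracted curves is zero. So the first map is onto over $\Q$, and the meridians are torsion.
\end{proof}

\subsection{Arbitrary energy levels}

The almost existence theorem \cite{HZ,MS} states that if a compact regular level of a function has a neighborhood of finite Hofer--Zehnder capacity, then almost every nearby level carries a periodic orbit. Together with Theorem \ref{thm:capacity} it gives the following.

\begin{cor}
Let $M$ be the link of an isolated singularity, and let $H$ be a smooth function which is proper onto an interval and is defined on an open subset of $SM$. Then almost every level of $H$ carries a periodic orbit. In particular, every closed stable hypersurface in $SM$, and so every closed hypersurface of contact type, has a closed characteristic.
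\end{cor}

This applies to a punctured neighborhood of $0$ in $X$ with the symplectic form induced from $\C^N$, since the Liouville flow embeds that neighborhood in $SM$.

\begin{rem}
The proof uses in an essential way that the whole negative end contracts to a point of a complex space, with a compact divisor over it. It does not apply to a general Stein fillable contact manifold, and we make no claim about the Weinstein conjecture in that generality.
\end{rem}

\end{document}
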